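\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Lie}{\mathcal L}
\newcommand{\pa}{\mathbf a}

\begin{document}

\title[Ricci-flat limit spaces of fractional dimension]
{Walls of Schwarzschild instantons and Ricci-flat limit spaces of fractional dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every dimension $n\geq 16$ we construct a complete Ricci-flat manifold whose
asymptotic cone has non-integer Hausdorff dimension. The singular set of the cone has
larger dimension than its regular set. Two questions of Cheeger and Colding, answered by
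Pan and Wei under a lower Ricci bound, therefore have negative answers even for Einstein
manifolds.

The metrics are obtained by gluing a lattice of Riemannian Schwarzschild spaces into a
region where a circle collapses, at the poles of a periodic Green's function.
\end{abstract}

\maketitle

\section{Introduction}

By Gromov's compactness theorem, a sequence of pointed complete $n$--manifolds with Ricci
curvature bounded below subconverges to a metric space $Y$. Cheeger and Colding
\cite{CC1,CC2} divided $Y$ into the regular set $\mathcal R$, where the tangent cones are
Euclidean, and the singular set $\mathcal S$. Without collapse, $Y$ has Hausdorff dimension
$n$ and $\mathcal S$ has codimension at least two. For Einstein manifolds the codimension
is at least four \cite{ChN}.

When the sequence collapses, $\mathcal S$ still has zero renormalised measure, and
Colding and Naber \cite{CoN} proved that almost all regular points have the same dimension.
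Cheeger and Colding asked whether $\dim_{\mathcal H}Y$ is always an integer, and whether
$\dim_{\mathcal H}\mathcal S\leq\dim_{\mathcal H}\mathcal R$. Pan and Wei \cite{PW} showed
that both statements fail. Their limits were identified as Grushin half-planes in
\cite{DHPW}. Other pathologies of collapsed limits appear in \cite{HNW,Zh}, and a positive
result in dimension two appears in \cite{BD}.

The manifolds of Pan and Wei contain collapsing round spheres, along which the Ricci
curvature tends to $+\infty$. This mechanism is excluded by the Einstein equation. The
collapsed Einstein limits that have been studied in detail, such as those of K3 surfaces
\cite{F,HSVZ,SZ} and Hattori's asymptotic cones \cite{Ha}, have integer dimension. As far as
we know, both questions have remained open for Einstein manifolds, and even under two-sided
Ricci bounds. We answer them here.

\begin{theorem}\label{thm:main}
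For every $n\geq16$ there is a complete simply connected Ricci-flat $n$--manifold $(X,g)$
such that $(X,R^{-2}g,o)$ converges as $R\to\infty$, in the pointed Gromov--Hausdorff sense,
to a space $Y$ with the following properties. The regular set of $Y$ is a smooth Riemannian
manifold of dimension $n-6$, and
\[
n-6<\dim_{\mathcal H}\mathcal S=\dim_{\mathcal H}Y<n-5 .
\]
\end{theorem}

Theorem \ref{thm:precise} describes the metrics. The manifold $X$ covers a manifold with
fundamental group $\Z^m$, $m=n-7$, whose end is asymptotic to a Kasner metric
\begin{equation}\label{eq:kasner}
dr^2+\sum_a r^{2p_a}dx_a^2,\qquad \sum_a p_a=\sum_a p_a^2=1 .
\end{equation}
The $m$ circles generating the fundamental group have a common negative exponent $-\alpha$.
Thus $Y$ is a Grushin half-space of dimension $m+1$ whose boundary has Hausdorff dimension
$m(1+\alpha)$. The problem is to achieve $m\alpha>1$.

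The closest earlier examples are the periodic solutions of Myers \cite{My} and
Korotkin--Nicolai \cite{KN}, and their higher dimensional versions due to
Khuri--Reiris--Weinstein--Yamada \cite{KRWY}. These are complete and Ricci-flat, with Kasner
ends. However, they have only one negative exponent, and \eqref{eq:kasner} forces it to
exceed $-1$. One shrinking circle is therefore never enough.

To change the exponents we use the idea behind Foscolo's collapsing metrics on the K3 surface
\cite{F}. There a metric with a short circle is modified by a harmonic function with poles on
a flat base. Gravitational instantons with a circle of finite length at infinity are glued in
at the poles, subject to a balancing condition. We apply this to the shrinking circle in the
product of an example from \cite{KRWY} with a flat torus $T^m$. Since we need the poles to
act on all directions of $T^m$, the ALF spaces of \cite{F} are replaced by the
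$n$--dimensional Riemannian Schwarzschild space. We place the poles on a fine lattice in a
single distant cross-section. This wall reverses the growth rate of the short circle and
decreases the growth rate of every other circle. Beyond the wall $T^m$ shrinks with
$\alpha\approx 4/(3m+8)$, so $m\alpha>1$ once $m\geq9$.

There is no hyperk\"ahler structure here, and this causes two difficulties. The non-degeneracy
of the building blocks no longer follows from a Weitzenb\"ock formula. Moreover, a force acts
on each instanton, and its vanishing determines the position of the wall.

\begin{remark*}
Hein--Sun--Viaclovsky--Zhang \cite{HSVZ} use Taub--NUT spaces over $T^2\times\R$ to join two
collapsed ends. Fine lattices of necks with a balancing condition occur in the doubling
construction of Kapouleas--Yang \cite{KY}. Small black holes have recently been glued into
static spaces with positive cosmological constant \cite{LR,Mc}. The change of exponents across
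our wall resembles the reflections of cosmological billiards \cite{DHN}.
\end{remark*}

\begin{remark*}
We do not claim that $16$ is the least possible dimension. Our manifolds are non-compact, and
we do not address limits of closed Einstein manifolds or of metrics with special holonomy.
\end{remark*}

\subsection*{Plan of the paper}
Section \ref{sec:gauge} sets up the equation. Section \ref{sec:blocks} describes the two
building blocks and proves their non-degeneracy. Section \ref{sec:green} treats the Green's
function and the balancing condition. Approximate solutions are built in Section
\ref{sec:approx} and corrected in Section \ref{sec:perturb}. Section \ref{sec:limit}
identifies the limit space.

\section{The gauged Einstein equation and Kasner metrics}\label{sec:gauge}

We write $\Delta$ for the trace of the Hessian, and $\Delta_L$ for the Lichnerowicz operator
with leading term $\nabla^*\nabla$.

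\subsection{The elliptic problem}
For a metric $g$ and a vector field $W$ put $E(g,W)=\Ric(g)-\frac12\Lie_Wg$. We use the
following maximum principle, which we take from \cite{FLW}.

\begin{lemma}\label{lem:soliton}
If $E(g,W)=0$ on a connected non-compact manifold and $|W|\to0$ at infinity, then $W=0$ and
$g$ is Ricci-flat.
\end{lemma}
\begin{proof}
The contracted Bianchi identity gives $\Delta W+\Ric(W)=0$. Since $2\Ric(W,W)=W(|W|^2)$, we
get $\Delta|W|^2+W(|W|^2)=2|\nabla W|^2\geq0$.
\end{proof}

Given a pair $(\bar g,\bar W)$, we use DeTurck's gauge and define
\begin{equation}\label{eq:Phi}
\Phi(h)=E\big(\bar g+h,\ \bar W+\tr_{\bar g+h}(\nabla^{\bar g+h}-\nabla^{\bar g})\big)
=E(\bar g,\bar W)+Lh+Q(h).
\end{equation}
Here $2L=\Delta_L-\Lie_{\bar W}$, and $Q$ vanishes to second order at $h=0$.

\begin{lemma}\label{lem:TT}
Let $g$ be complete, non-compact and Ricci-flat. Suppose that $\Delta_Lh=0$ and that $h$ and
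$\nabla h$ tend to zero at infinity. Then $h$ is trace-free and divergence-free, and it solves
the linearised Einstein equation. Suppose also that $h=\Lie_Ug$ away from finitely many
submanifolds of codimension two, with $U$ locally bounded. Then $U$ is smooth and
$\Delta U=0$. In particular, $h=0$ if $U\to0$ at infinity.
\end{lemma}
\begin{proof}
The trace and divergence of $h$ are annihilated by $\nabla^*\nabla$, so they vanish by the
maximum principle. A cut-off argument shows that $h=\Lie_Ug$ holds weakly everywhere. Its trace
and divergence give $\Delta U=0$.
\end{proof}

\subsection{Torus-invariant solutions}
On a coordinate domain let $g_0$ be the Euclidean metric, $\nabla^0$ its connection, and
$W^0(g)=\tr_g(\nabla^g-\nabla^0)$. If $g=g_0+2\mu u+O(\mu^2)$, then
\begin{equation}\label{eq:flat}
E(g,W^0(g))=-\mu\Delta u+O(\mu^2).
\end{equation}
For $g=e^{2\nu(t)}dt^2+\sum e^{2\beta_a(t)}dx_a^2$ we have
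$W^0=e^{-2\nu}(\nu'-\sum\beta_a')\partial_t$. In the natural orthonormal frame $E(g,W^0)$ is
diagonal, with entries $-e^{-2\nu}(\nu''-\nu'^2+\sum\beta_a'^2)$ and $-e^{-2\nu}\beta_a''$. It
therefore vanishes exactly when
\begin{equation}\label{eq:ode}
\beta_a''=0,\qquad (e^{-\nu})''=\Big(\sum\beta_a'^2\Big)e^{-\nu}.
\end{equation}
The Kasner metrics arise when in addition $\nu'=\sum\beta'_a$.

The coordinate planes of \eqref{eq:kasner} have curvatures $p_a(1-p_a)r^{-2}$ and
$-p_ap_br^{-2}$. Regard a diagonal tensor depending only on $r$ as the vector $(h_0,h_a)$ of
its orthonormal components. A direct computation gives
\begin{equation}\label{eq:indicial}
r^2\Delta_Lh=-(r\partial_r)^2h+2\langle v,h\rangle v,\qquad v=(-1,p_a),\quad |v|^2=2 .
\end{equation}
The indicial roots are thus $0$ and $\pm2$.

\section{The building blocks}\label{sec:blocks}

Fix $m\geq1$, and put $k=m+5$ and $\delta=\frac1{10}$. We work in dimension $k+2$. On an end
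with radial function $r$, the space $C^{l,1/2}_\gamma$ consists of tensors of size $r^\gamma$
whose derivatives and H\"older quotients are measured at scale $r$, as in \S\ref{sec:spaces}.
Estimates for smooth tensors include the corresponding estimates for their derivatives.

\subsection{The Schwarzschild space}
Write $\xi=(t,y,x)\in\R\times\R^5\times\R^m$ and $\phi=\frac14(\epsilon/|\xi|)^{k-1}$. On
$\{\phi\leq 1\}$ the formula
\[
g_\epsilon=\Big(\frac{1-\phi}{1+\phi}\Big)^2d\tau^2+(1+\phi)^{\frac4{k-1}}|d\xi|^2,
\qquad \tau\in\R/\ell\Z,\quad \ell=\frac{4\pi\epsilon}{k-1},
\]
defines a complete Ricci-flat metric on $\R^2\times S^k$. We call $\{\phi=1\}$ the horizon. Let
$\Gamma_0=-|\xi|^{1-k}/((k-1)|S^k|)$ be the fundamental solution of $\Delta$ on $\R^{k+1}$. Then
\begin{equation}\label{eq:schw}
g_\epsilon=g_0+\mathfrak m\,\Gamma_0\,\Theta+O(\phi^2),\qquad
\mathfrak m=(k-1)|S^k|\epsilon^{k-1},\quad \Theta=d\tau^2-\frac{|d\xi|^2}{k-1}.
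\end{equation}
In the $\xi$ directions $\sqrt{\det g_\epsilon}\,g_\epsilon^{ab}=(1-\phi^2)\delta^{ab}$, so
$W^0(g_\epsilon)=O(\phi^2/|\xi|)$. Hence for each linear function $l(\xi)$ there is a harmonic
function $\hat l=l+O(\epsilon^k|\xi|^{1-k})$. Its Hessian lies in the kernel of $\Delta_L$.

We put $\psi=2\mathfrak m^{-1}\nabla^2\hat t$. Computing Christoffel symbols from
\eqref{eq:schw}, we find that $|\psi|\leq C|\xi|^{-k}$. As $\epsilon\to0$, $\psi$ converges away
from $\xi=0$ to
\begin{equation}\label{eq:psi}
(\psi_0)_{ab}=\Theta_{ab}\,\partial_t\Gamma_0-\Theta_{tb}\,\partial_a\Gamma_0
-\Theta_{ta}\,\partial_b\Gamma_0 .
\end{equation}

The next result is a form of the perturbative uniqueness of static black holes; compare
\cite{Ko}. We include a proof based on the conformal change used in \cite{AM}.

\begin{prop}\label{prop:schw}
The $\tau$--invariant solutions of $\Delta_Lh=0$ with $h=O(|\xi|^{-\delta})$ are the tensors
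$\nabla^2\hat l$. On $\tau$--invariant tensors, the image of
$\Delta_L\colon C^{2,1/2}_{-\delta}\to C^{0,1/2}_{-\delta-2}$ is their $L^2$--annihilator.
\end{prop}
\begin{proof}
Take $\epsilon=1$. On invariant tensors $\Delta_L$ is asymptotic to the Laplacian of
$\R^{k+1}$. By standard weighted theory \cite{LM}, the second statement follows from the first,
and any solution as above is $O(|\xi|^{1-k})$. By Lemma \ref{lem:TT}, $h$ solves the linearised
Einstein equation. We first show that it is a Lie derivative. Write $g_1=V^2d\tau^2+\gamma$ and
treat separately the parts of $h$ that are odd and even under $\tau\mapsto-\tau$.

The odd part is $2V^2d\tau\cdot a$, where the $1$--form $a$ is smooth up to the horizon and
$d^*_\gamma(V^3da)=0$. Integration by parts gives $da=0$. So $a=df$, and the odd part is the Lie
derivative along $f\partial_\tau$.

The even part is a variation of the static equations $V\Ric_\gamma=\nabla^2V$, $\Delta V=0$.
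Set $V=\tanh(\varphi/2)$ and $\hat\gamma=(1-V^2)^{2/(k-1)}\gamma$. With respect to $\hat\gamma$
the equations become
\begin{equation}\label{eq:static}
\Delta\varphi=0,\qquad
\Ric=\coth\varphi\,\nabla^2\varphi+\frac{|d\varphi|^2\hat\gamma-d\varphi^2}{k-1}.
\end{equation}
The Schwarzschild solution is the half-cylinder $du^2+g_{S^k}$ with $\varphi=(k-1)u$. Let $q$
be the variation of
\[
|d\varphi|^2_{\hat\gamma}=4|dV|^2_\gamma\,(1-V^2)^{-2k/(k-1)} .
\]
It is bounded, by the decay of $h$. It vanishes on the horizon, because smoothness fixes
$|dV|=2\pi/\ell$ there. Since $\nabla^2\varphi=0$ on the cylinder, the linearised Bochner
formula reads
\[
\Delta q=\coth\varphi\,\langle dq,d\varphi\rangle .
\]
The function $\cosh\varphi$ solves the same equation. The maximum principle gives
$|q|\leq\eta\cosh\varphi$ for every $\eta>0$, so $q=0$.

Subtract a Lie derivative to make the variation of $\varphi$ vanish. Subtract another, along a
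field tangent to the spheres and found by integrating from $u=0$, to remove the mixed
components. Since $q=0$, the variation of $\hat\gamma$ is now a family $b(u)$ of tensors on
$S^k$. The first equation in \eqref{eq:static} and the mixed part of the second say that $b'$
is transverse traceless. The tangential part says
\[
b''+(k-1)\coth\varphi\;b'=2\big(D\Ric_{S^k}(b)-(k-1)b\big).
\]
The operator on the right preserves the transverse traceless tensors, where it equals
$\nabla^*\nabla+2$, and also their orthogonal complement. The component of $b$ in the complement
is independent of $u$. It is therefore an infinitesimal Einstein deformation of the round
sphere, hence a Lie derivative. For the transverse traceless component $b_1$, the function
$\sinh\varphi\,\langle b_1,b_1'\rangle_{L^2}$ vanishes at $u=0$ and is non-decreasing. So
$\|b_1\|_{L^2}$ is non-decreasing. But $b_1$ is unaffected by our conformal and gauge changes, so
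it tends to zero. Thus $b_1=0$.

We have shown that $h=\Lie_Ug_1$ with $U$ invariant and locally bounded. By Lemma \ref{lem:TT},
$U$ is smooth and harmonic. The inequality $|\nabla^2U|\leq C(|\nabla h|+|\mathrm{Rm}||U|)$,
integrated along rays and spheres, shows that $U$ is a Euclidean Killing field plus $o(1)$.
After subtracting a Killing field of $g_1$ and a field $\nabla\hat l$, we obtain a harmonic field
tending to zero, which vanishes.
\end{proof}

\subsection{The periodic core}
Use cylindrical coordinates $(\rho,z)$ on $\R^3$. For $i\in\Z/5$ let $I_i$ be the subset
$[i-1,i]+5\Z$ of the axis. Let $U_i$ be the axisymmetric function, $5$--periodic in $z$, such
that $\Delta U_i$ is $2\pi$ times the length measure on $I_i$ and
$U_i=\frac15\log\rho+O(e^{-\rho})$ at infinity. It is obtained by Fourier expansion in $z$. We
have $\sum U_i=\log\rho$, and the potential of a segment gives
\begin{equation}\label{eq:rods}
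0\leq\rho\,\partial_\rho U_i\leq1,\qquad
|\partial_zU_i|\leq C/\operatorname{dist}\big((\rho,z),\{0\}\times\Z\big).
\end{equation}
By the generalised Weyl ansatz \cite{ER}, the metric
$g_S=e^{2\nu}(d\rho^2+dz^2)+\sum e^{2U_i}d\theta_i^2$ is Ricci-flat when
\begin{equation}\label{eq:nu}
\partial_\rho\nu=-\frac1{2\rho}+\frac\rho2\sum\big((\partial_\rho U_i)^2-(\partial_zU_i)^2\big),
\qquad \partial_z\nu=\rho\sum\partial_\rho U_i\,\partial_zU_i .
\end{equation}
We normalise $\nu=-\frac25\log\rho+O(e^{-\rho})$. Then $\nu$ is even and $1$--periodic in $z$.

For a suitable common period $\ell_0$ of the $\theta_i$, the metric extends smoothly across
$\rho=0$, with the $i$th circle closing up on $I_i$. The result is one of the complete solitons
of \cite{KRWY}. Near the axis, $e^{2\nu}$ is bounded by a multiple of the inverse distance to
$\{0\}\times\Z$.

Let $S$ be the quotient in which $z\in\R/5P\Z$, for an integer $P$ to be chosen later. This is a
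$7$--manifold whose fundamental group is generated by the $z$--circle. Up to $O(e^{-\rho})$ its
end is
\begin{equation}\label{eq:coreend}
\rho^{-4/5}(d\rho^2+dz^2)+\rho^{2/5}|d\theta|^2 .
\end{equation}
With $r=\frac53\rho^{3/5}$, this is the Kasner metric with exponents
$(-\frac23,\frac13,\dots,\frac13)$.

Let $T^m=\R^m/\Z^m$. Let $G_0$ be the finite group of isometries of $S\times T^m$ generated by
the sign changes of the individual $\theta_i$ and $x_a$, the permutations of the $x_a$, and the
maps $z\mapsto z+1$ and $z\mapsto-z$ combined with the corresponding permutations of the
$\theta_i$. Call a tensor \emph{fully invariant} if it is invariant under $G_0$ and under
translations in $\theta$ and $x$.

\begin{prop}\label{prop:core}
On fully invariant tensors on $S\times T^m$, the operator
$\Delta_L\colon C^{2,1/2}_{\delta}\to C^{0,1/2}_{\delta-2}$ has a bounded right inverse.
\end{prop}
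\begin{proof}
On the model end, split a tensor into its average in $z$ and a remainder. The average is
diagonal and is governed by \eqref{eq:indicial}. The remainder is bounded on each circle by
$C\rho^{-1}\sup r|\nabla h|$. On a distant exterior domain its Schauder estimate therefore has
no lower order term. The method of continuity, starting from $\Delta_L+Kr^{-2}$ with $K$ large,
then solves its Dirichlet problem uniquely in any given polynomial weight. Thus only the roots
$0,\pm2$ matter, and the usual theory \cite{LM} applies. The operator is Fredholm. Since the
volume form is asymptotic to a multiple of $r\,dr$, its cokernel consists of the solutions of
$\Delta_Lh=0$ with $h=O(r^{-\delta})$. These are in fact $O(r^{-3/2})$. We show that they vanish.

The coefficient of $|dx|^2$ in $h$ is harmonic and decays, so it is zero. By invariance,
\[
h=h_B+2\sum u_ie^{2U_i}d\theta_i^2,
\]
where $h_B$ is a tensor in $(\rho,z)$, $|u_i|\leq|h|$ and $|du_i|\leq|\nabla h|$. By Lemma
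\ref{lem:TT}, $h$ solves the linearised Einstein equation.

For metrics $g_B+\sum e^{2U_i}d\theta_i^2$, the Einstein equation implies that
$*_Bd\,e^{\sum U_i}$ is closed. For $g_S$ this form is $dz$. Its variation is therefore closed.
The Euclidean norm of the variation in the $(\rho,z)$--plane is at most
$C(|h|+\rho e^\nu|\nabla h|)\leq C(1+\rho)^{-9/10}$. It is $1$--periodic in $z$, and its period
vanishes, as one sees by letting $\rho\to\infty$. So it equals $d\dot z$ for a $1$--periodic
Lipschitz function $\dot z$. We normalise $\dot z$ to vanish on $\{0\}\times\Z$, and put
\[
U=\Big(\sum u_i\Big)\rho\,\partial_\rho+\dot z\,\partial_z .
\]
The variation $h-\Lie_Ug_S$ fixes $e^{\sum U_i}=\rho$ and $*_Bd\rho=dz$. Hence it is a variation
$(\dot\nu,\dot U_i)$ within the Weyl ansatz. In particular, $\dot U_i=u_i-U(U_i)$ is harmonic on
$\R^3$ away from the axis. It is bounded by \eqref{eq:rods} and the normalisation of $\dot z$,
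and it tends to zero as $\rho\to\infty$. The axis is removable, so $\dot U_i=0$. By
\eqref{eq:nu}, $\dot\nu$ is constant. It vanishes because both $h$ and $\Lie_Ug_S$ decay.

Thus $h=\Lie_Ug_S$. The field $U$ is locally bounded, and $|U|=O(\rho^{-3/10})$ at infinity.
Lemma \ref{lem:TT} gives $h=0$.
\end{proof}

\section{Green's function on a punctured cylinder}\label{sec:green}

Near the wall our manifold will collapse, modulo its lattice of symmetries, to the flat cylinder
$Z=\R\times(\R^k/\Z^k)$. We use coordinates $\xi=(t,y,x)$ on $Z$ and write $|\xi|$ for the
distance from the origin.

\subsection{The Green's function}
Fourier expansion gives a fundamental solution $\Gamma$ of $\Delta$ on $Z$, with pole at the
origin, such that $|\Gamma-\frac12|t||\leq C|\xi|^{1-k}e^{-|t|}$. Near the origin
$\Gamma-\Gamma_0$ is smooth and even.

\begin{lemma}\label{lem:cyl}
If $|f|\leq|\xi|^{-2-\delta}$ and $\int_Zf=\int_Ztf=0$, then $|\Gamma*f|\leq C|\xi|^{-\delta}$.
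\end{lemma}
\begin{proof}
For the kernel $\Gamma-\frac12|t|$ this is the usual estimate for Newtonian potentials, since
$0<\delta<k-1$. For $t\geq0$, the moment conditions turn the convolution with $\frac12|t|$ into
$\int_{t'>t}(t'-t)f$, which is $O((1+t)^{-\delta})$. The case $t\leq0$ is the same.
\end{proof}

\subsection{The balancing condition}
Let $\mathcal D\cong\R^4$ be the space of constant tensors
$A_tdt^2+A_\tau d\tau^2+A_y|dy|^2+A_x|dx|^2$. It contains $\Theta$. The construction has nine
parameters,
\[
\pa=(A,\lambda,\kappa,\sigma)\in\mathcal D\times\R^3\times\R\times\R,\qquad
\lambda=(\lambda_\tau,\lambda_y,\lambda_x).
\]
Put $|\lambda|^2=\lambda_\tau^2+5\lambda_y^2+m\lambda_x^2$ and define elements of $\mathcal D$ by
\[
\Lambda^-=(3-6\kappa,-2,1,0),\qquad \Lambda^+=(|\lambda|,\lambda_\tau,\lambda_y,\lambda_x).
\]
These will be the growth rates of the metric on the two sides of the wall, and $\sigma$ will
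measure the mass of the wall. The obstruction to gluing will converge to
\[
\mathcal B(\pa)=\Big(-A,\ \Lambda^-+\sigma\Theta-\Lambda^+,\
\frac{12\kappa-k(\sigma-4)}{2(k-1)}\Big)\in\mathcal D\times\mathcal D\times\R .
\]

\begin{lemma}\label{lem:balance}
The map $\mathcal B$ has a non-degenerate zero $\pa_*$, given by $A=0$, $\kappa=0$, $\sigma=4$
and $\lambda=(2m+8,m,-4)/(m+4)$. At this point $|\lambda|=(3m+8)/(m+4)$.
\end{lemma}
\begin{proof}
The first eight equations say that $A=0$, that
$\lambda=(\sigma-2,1-\frac\sigma{k-1},-\frac\sigma{k-1})$, and that $6\kappa=T-|\lambda|$, where
$T=3-\frac\sigma{k-1}$. They cut out a curve transversally. On this curve
\[
|\lambda|^2-T^2=\frac k{k-1}\,\sigma(\sigma-4).
\]
The last equation becomes $\frac k2(\sigma-4)+|\lambda|-T=0$. Its left side vanishes at
$\sigma=4$ and has positive derivative there.
\end{proof}

From now on $\pa$ lies in a small closed ball about $\pa_*$ containing no other zero of
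$\mathcal B$. All estimates are uniform on this ball.

\section{Approximate Ricci-flat metrics}\label{sec:approx}

\subsection{The manifold $M_N$}
Given a large integer $N$, define positive numbers $\mu,\epsilon,\rho_0,c$ by
\[
5(1-\kappa)\mu c\rho_0^{3/5}=1,\qquad \ell_0c\rho_0^{1/5}=N,\qquad
5Pc\rho_0^{-2/5}=\ell,\qquad \mathfrak m=2\sigma\mu .
\]
Recall that $\ell$ and $\mathfrak m$ are fixed multiples of $\epsilon$ and $\epsilon^{k-1}$.
These monomial equations have a unique solution. For fixed $P$ it satisfies
\begin{equation}\label{eq:scales}
N\asymp\epsilon^{-m/5},\qquad \mu\asymp\epsilon^{k-1},\qquad
\rho_0\asymp\epsilon^{-k},\qquad c\asymp\epsilon^{1-2k/5}.
\end{equation}
Thus $\epsilon,\mu\to0$ and $c\to\infty$ as $N\to\infty$.

Give $S\times T^m$ the metric $g_c=c^2g_S+|dx|^2$, and introduce coordinates by
\[
\rho=\rho_0e^{5\mu t},\qquad \tau=c\rho_0^{-2/5}z\in\R/\ell\Z,\qquad
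y=c\rho_0^{1/5}\theta\in(\R/N\Z)^5 .
\]
By \eqref{eq:coreend}, up to a relative error $O(e^{-\rho})$ the metric $g_c$ equals
\begin{equation}\label{eq:inner}
(1-\kappa)^{-2}e^{6\mu t}dt^2+e^{-4\mu t}d\tau^2+e^{2\mu t}|dy|^2+|dx|^2 .
\end{equation}

Consider the $N^5$ circles given by $t=0$, $y\in\Z^5$, $x=0$. Replace the neighbourhood
$|\xi|\leq\frac14$ of each by the region $|\xi|\leq\frac14$ of the Schwarzschild space, and call
the result $M_N$. These surgeries kill the $z$--circle, so $\pi_1(M_N)=\Z^m$. The finite group
$G$ generated by $G_0$ and the integer translations in $y$ acts on $M_N$. It contains the
rotation of the $\tau$--circle of order $P$. All tensors on $M_N$ are taken to be $G$--invariant.

\subsection{The metric and the vector field}
Define
\begin{align*}
g_-&=\big((1-\kappa)e^{-3\mu t}+\kappa e^{3\mu t}\big)^{-2}dt^2
+e^{-4\mu t}d\tau^2+e^{2\mu t}|dy|^2+|dx|^2,\\
g_+&=\exp\big(2\mu(A+t\Lambda^+)\big),
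\end{align*}
where the exponential is that of diagonal matrices. By \eqref{eq:ode},
$E(g_\pm,W^0(g_\pm))=0$.

Let $\chi(|\xi|)$ be a cut-off equal to $1$ for $|\xi|\leq\frac18$ and to $0$ for
$|\xi|\geq\frac14$. Let $\zeta(t)$ be a cut-off equal to $0$ for $t\leq-1$ and to $1$ for
$t\geq1$. Put $\rho_1=\mu\rho_0\asymp\epsilon^{-1}$. On $\rho\geq2\rho_1$ set
\[
\bar g=\chi g_\epsilon+(1-\chi)\big((1-\zeta)g_-+\zeta g_+\big).
\]
On $\rho\leq\rho_1$ set $\bar g=g_c$. In between, interpolate from $g_c$ to $g_-$ with a fixed
cut-off in $\rho/\rho_1$.

Let $\bar W=W^0(\bar g)$ where $\rho\geq2\rho_1$ and $|\xi|\geq\frac18$. Cut it off so that it
vanishes for $\rho\leq\rho_1$ and for $|\xi|\leq\frac1{16}$. The pair $(\bar g,\bar W)$ defines
the operator $\Phi$ of \eqref{eq:Phi}.

\subsection{The error}
The tensor $\Phi(0)=E(\bar g,\bar W)$ is supported in two regions. The first is
$\{|t|\leq1,\ |\xi|\geq\frac1{16}\}$. There \eqref{eq:schw} gives
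$\bar g=g_0+2\mu u_\pa+O(\mu^2)$, where
\[
u_\pa=\chi\sigma\Gamma_0\Theta+(1-\chi)\big((1-\zeta)t\Lambda^-+\zeta(A+t\Lambda^+)\big).
\]
Cutting off $W^0(g_\epsilon)$ costs $O(\mu^2)$. So \eqref{eq:flat} yields
\begin{equation}\label{eq:err1}
\Phi(0)=-\mu\Delta u_\pa+O(\mu^2).
\end{equation}

The second region is $\rho_1\leq\rho\leq2\rho_1$, where the distance from the axis is comparable
to $\mu^{-2/5}$. The metric \eqref{eq:inner} is Ricci-flat and has $W^0=0$. The metrics $g_-$ and
$g_c$ differ from it by $O(e^{6\mu t})=O(\mu^{6/5})$ and $O(e^{-\rho_1})$ respectively. Hence in
this region
\begin{equation}\label{eq:err2}
\mu^{-4/5}\,\Phi(0)=O(\mu^{6/5}).
\end{equation}

\section{Perturbation to Ricci-flat metrics}\label{sec:perturb}

\subsection{Function spaces}\label{sec:spaces}
Choose a smooth scale function $s$ and a weight $w$, uniformly comparable to the following.
\[
\begin{array}{c|c|c}
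\text{region}&s&w\\ \hline
t\leq-1/\mu,\ \text{including the axis}&c(1+\rho)^{3/5}&(\mu^2s)^\delta\\
|t|\leq1/\mu&|\xi|&s^{-\delta}\\
t\geq1/\mu&\mu^{-1}e^{|\lambda|\mu t}&s^{-\delta}
\end{array}
\]
We may assume that $s^i|\nabla^i\log s|$ and $s^i|\nabla^i\log w|$ are bounded for each $i\geq1$.
The same is true of $s^{2+i}|\nabla^i\mathrm{Rm}|$ and $s^{1+i}|\nabla^i\bar W|$ for $i\geq0$.
All these bounds are independent of $P$, provided $N$ is large in terms of $P$.

At a point $q$, rescale $\bar g$ by $s(q)^{-2}$ and pull back by the exponential map to a ball of
small fixed radius. These balls have uniformly bounded geometry, so Schauder estimates hold on
them with uniform constants. Let $\|h\|_{l,q}$ be the $C^{l,1/2}$ norm on this ball of the
components of $h$ in a radially parallel $\bar g$--orthonormal frame. Define Banach spaces of
$G$--invariant symmetric tensors by
\[
\|h\|_{\mathcal E}=\sup_q w^{-1}\|h\|_{2,q},\qquad
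\|f\|_{\mathcal F}=\sup_q s^2w^{-1}\|f\|_{0,q}.
\]
Define $\mathcal F^1$ like $\mathcal F$, with $C^1$ in place of $C^{0,1/2}$.

In the region of \eqref{eq:err2} we have $w\asymp\mu^{4/25}$, and $\frac65>1+\frac4{25}$. Also
$\sup w\leq C\epsilon^{-\delta}$. Therefore
\begin{equation}\label{eq:nonlinear}
\|\Phi(0)\|_{\mathcal F}\leq C\mu,\qquad
\|Q(h)-Q(h')\|_{\mathcal F}\leq
C\epsilon^{-\delta}\big(\|h\|_{\mathcal E}+\|h'\|_{\mathcal E}\big)\|h-h'\|_{\mathcal E},
\end{equation}
as long as $\epsilon^{-\delta}h$ and $\epsilon^{-\delta}h'$ are small in $\mathcal E$.

\subsection{The linear problem}
Fix a non-zero bump function $\chi_0\geq0$ supported in $[2,3]$. Near each horizon put
$\omega=\epsilon^{k-2-\delta}\chi_0(|\xi|/\epsilon)\psi$. Let $\zeta_1(t)=\zeta(t-2)$. For
$\mathbf b=(B,B',e)\in\mathcal D\times\mathcal D\times\R$ set
\[
\Omega(\mathbf b)=\partial_t^2\big(\zeta_1\,(B+tB')\big)+e\,\omega .
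\]

\begin{prop}\label{prop:linear}
If $P$ is sufficiently large, then for all large $N$ there is a linear map
$f\mapsto(h,\mathbf b)$ on $\mathcal F$ such that
\[
Lh=f+\Omega(\mathbf b),\qquad \|h\|_{\mathcal E}+|\mathbf b|\leq C\|f\|_{\mathcal F},
\]
where $C$ is independent of $N$ and $\pa$.
\end{prop}
\begin{proof}
By a Neumann series it suffices to solve the equation with an error of norm at most
$\frac12\|f\|_{\mathcal F}$.

\emph{Step 1: gaining a derivative.} Let $L_0=\frac12\nabla^*\nabla+Ks^{-2}$, with $K$ so large
that $L_0w\geq s^{-2}w$. Kato's inequality, the maximum principle on an exhaustion, and Schauder
estimates give a bounded inverse $L_0^{-1}\colon\mathcal F\to\mathcal E$. Since $L-L_0$ has order
one,
\[
f=LL_0^{-1}f+f',\qquad \|f'\|_{\mathcal F^1}\leq C_0\|f\|_{\mathcal F},
\]
with $C_0$ independent of $P$ and $N$. It remains to treat $f'$.

\emph{Step 2: localising and averaging.} Modulo $G$ there are four necks:
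\[
\epsilon\leq|\xi|\leq\tfrac1{16},\qquad 3\leq\pm t\leq1/\mu,\qquad
2\rho_1\leq\rho\leq e^{-5}\rho_0 .
\]
Across each, $\log s$ varies by an amount comparable to $|\log\epsilon|$. They divide $M_N$ into
five pieces: the Schwarzschild piece, the cylinder piece, two Kasner pieces and the core.

Cut each neck into five equal parts in $\log s$. Take a partition of unity $\{\chi_i\}$, one
function for each piece, varying only in the middle parts. Take cut-offs $\beta_i$ equal to $1$ on
the support of $\chi_i$ and varying only in the adjacent parts. We choose them to depend only on
$|\xi|$ or on $t$, with scale-invariant derivatives $O(1/|\log\epsilon|)$.

Let $f_i$ be the average of $\chi_if'$ over the following torus, which acts isometrically on its
support: the $\tau$--circle for the Schwarzschild and cylinder pieces, the $(\tau,y,x)$--torus for
the Kasner pieces, and the $(y,x)$--torus for the core.

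Modulo $G$, every element of this torus is the time-one flow of a Killing field $J$ with
$|J|+s|\nabla J|\leq\eta s$ on the support of $\chi_i$. On the Schwarzschild piece we can take
$\eta=C/P$. On the other pieces $\eta\to0$ as $N\to\infty$. Indeed, on the cylinder piece
$s/\epsilon\to\infty$. On the core we can take $\eta=C(N^{-1}+c^{-1})$. On the inner Kasner piece
we add $C(|t|^{-1}+\rho^{-1})$ to this. On the outer one, $t\to\infty$ and each component of
$\lambda$ is less than $|\lambda|$.

Interpolation between $C^0$ and $C^1$ now gives
\begin{equation}\label{eq:average}
\|\chi_if'-f_i\|_{\mathcal F}\leq C\eta^{1/2}\|f'\|_{\mathcal F^1}.
\end{equation}
We fix $P$ so that, for large $N$, these errors sum to at most $\frac14\|f\|_{\mathcal F}$.

\emph{Step 3: the model problems.} For each piece we find $h_i$, bounded with weight $w$, that
solves a model equation $L_ih_i=f_i+\Omega(\mathbf b_i)$.

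On the Schwarzschild piece take $L_i=\frac12\Delta_L$ for $g_\epsilon$. The only linear functions
of $\xi$ invariant under the stabiliser of a horizon are the multiples of $t$. Since
$\int\langle\omega,\psi\rangle>0$, Proposition \ref{prop:schw} and scaling solve the equation
modulo $\omega$.

On the cylinder piece take $L_i=-\frac12\Delta$ on $Z$. By $G$--invariance, the moments
$\int f_i$ and $\int tf_i$ lie in $\mathcal D$. The moments of $\Omega(B,B',0)$ are $B'$ and $-B$.
We cancel both moments and apply Lemma \ref{lem:cyl} and Schauder estimates.

On the Kasner pieces let $L_i$ be the linearisation at $(g_\pm,W^0(g_\pm))$ on $\pm t>0$. This is
an ordinary differential operator on $\mathcal D$--valued functions. Use the variable
$u=|\lambda|\mu t$ for $t>0$ and $u=-3\mu t$ for $t<0$. Up to a constant factor, the weight is
$u^{-\delta}$ near $u=0$ and $e^{-\delta u}$ near $u=\infty$. At $\pa=\pa_*$ both metrics are
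Kasner metrics. By \eqref{eq:indicial}, the operator is then, up to a scalar factor, a direct sum
of copies of $-\partial_u^2$ and $-\partial_u^2+4$. We invert the first by integrating twice from
infinity. For the second we solve the Dirichlet problem on $[1,\infty)$ and continue the solution
to $(0,1]$. Both right inverses are bounded because $0<\delta<1$. For $\pa$ near $\pa_*$, the
coefficients are uniformly close on $[0,\infty)$ to those at $\pa_*$. So the right inverse
persists if our ball of parameters is small enough.

On the core take $L_i=\frac12\Delta_L$ for $g_c$, and use Proposition \ref{prop:core} and scaling.

\emph{Step 4: patching.} On the support of $\beta_i$, the scale-invariant coefficients of $L-L_i$
tend to zero. They vanish on the Schwarzschild and Kasner pieces. They are
$O((\epsilon/s)^{k-1}+\mu s)$ on the cylinder piece and $O((\rho/\rho_0)^{6/5}+e^{-\rho_1})$ on the
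core. The commutators $[L,\beta_i]$ have norm $O(1/|\log\epsilon|)$. Hence
$h=L_0^{-1}f+\sum\beta_ih_i$ and $\mathbf b=\sum\mathbf b_i$ solve the equation with error at most
$(\frac14+o(1))\|f\|_{\mathcal F}$.
\end{proof}

\subsection{The non-linear problem}
Since $\mu\epsilon^{-\delta}\to0$, Proposition \ref{prop:linear}, \eqref{eq:nonlinear} and the
contraction principle give, for large $N$, a solution of
\begin{equation}\label{eq:reduced}
\Phi(h)=\mu\,\Omega(B,B',e),\qquad \|h\|_{\mathcal E}\leq C\mu,\qquad |B|+|B'|+|e|\leq C .
\end{equation}
It is smooth by elliptic regularity. Put $\hat e=e\,\ell^{-1}\int\langle\omega,\psi\rangle$, the
integral being taken near one horizon, and define
\[
\mathcal B_N(\pa)=(B,B',\hat e).
\]

For fixed $N$, the map $\mathcal B_N$ is continuous. To see this, identify the manifolds $M_N$ for
different $\pa$ by a continuous family of equivariant diffeomorphisms. Consider families of
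tensors that are bounded in the weighted norm and continuous in $\pa$ in $C^0_{\mathrm{loc}}$. The
operator $L_0^{-1}$ preserves such families, by uniqueness and the Arzel\`a--Ascoli theorem. The
data $f_i$ other than the outer one have compact support and are bounded in $C^1$, so they are
continuous in $C^{0,1/2}$. The outer inverse is built from uniformly convergent integrals.
Finally, all the Neumann series and the fixed point iteration converge uniformly in $\pa$.

\begin{prop}\label{prop:obstruction}
As $N\to\infty$, $\mathcal B_N$ converges uniformly to $\mathcal B$.
\end{prop}
\begin{proof}
Take a sequence $N\to\infty$ along which $\pa$, $B$ and $B'$ converge. After passing to a
subsequence, $h/2\mu$ converges locally in $C^2$ on $Z\setminus\{0\}$ to a $\tau$--independent
tensor $h_\infty$ with $|h_\infty|\leq C|\xi|^{-\delta}$. By \eqref{eq:err1} and
\eqref{eq:reduced},
\[
H=u_\pa+h_\infty+\zeta_1(B+tB')
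\]
is harmonic on $Z\setminus\{0\}$. The difference $H-\sigma\Gamma\Theta$ has a removable
singularity and grows at most linearly, so it is affine in $t$. As $t\to-\infty$ we have
$H=t\Lambda^-+o(1)$. Hence
\[
H=\sigma\Gamma\Theta+t\big(\Lambda^-+\tfrac\sigma2\Theta\big).
\]
Letting $t\to+\infty$ gives $B=-A$ and $B'=\Lambda^-+\sigma\Theta-\Lambda^+$. Near the origin
$h_\infty=H-\sigma\Gamma_0\Theta$ is diagonal, smooth and harmonic, and
\begin{equation}\label{eq:slope}
\partial_th_\infty(0)=\Lambda^-+\tfrac\sigma2\Theta .
\end{equation}

On $|\xi|\leq\frac1{16}$, equation \eqref{eq:reduced} reads $\frac12\Delta_Lh+Q(h)=\mu e\omega$.
Pair it with $\tilde\chi\psi$, where $\tilde\chi=\chi(4|\xi|)$. Since
$|Q(h)|\leq C\mu^2|\xi|^{-2-2\delta}$ and $|\psi|\leq C|\xi|^{-k}$, we get
\[
\hat e=\frac1\ell\int\Big\langle\frac h{2\mu},\Delta_L(\tilde\chi\psi)\Big\rangle
+O(\mu\epsilon^{-1-2\delta}).
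\]
The error tends to zero by \eqref{eq:scales}. The integrand is supported on a fixed annulus
$\mathcal A$, so $\hat e\to-\int_{\mathcal A}\langle h_\infty,\Delta(\tilde\chi\psi_0)\rangle$.

By \eqref{eq:psi}, the diagonal part of $\psi_0$ is $\Theta^*\partial_t\Gamma_0$, where $\Theta^*$
is $\Theta$ with the sign of its $dt^2$ entry reversed. The distribution
$\Delta(\tilde\chi\psi_0)$ annihilates the harmonic tensor $h_\infty$, and its part at the origin
contributes $-\langle\Theta^*,\partial_th_\infty(0)\rangle$. Therefore
$\hat e\to-\langle\Theta^*,\partial_th_\infty(0)\rangle$. Finally,
\[
\langle\Theta^*,\Lambda^-\rangle=-\frac{2k+6\kappa}{k-1},\qquad
\langle\Theta^*,\Theta\rangle=\frac k{k-1}.
\]
With \eqref{eq:slope}, this gives the last component of $\mathcal B$.
\end{proof}

\begin{theorem}\label{thm:precise}
Let $m\geq1$. For all large $N$ the $(m+7)$--manifold $M_N$, whose fundamental group is $\Z^m$,
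carries a complete Ricci-flat metric $g_N$. Outside a compact set, $M_N$ is the product of a
half-line with $S^1\times T^5\times T^m$. After constant rescalings of the torus coordinates,
\[
g_N=dr^2+r^{2p_\tau}d\tau^2+r^{2p_y}|dy|^2+r^{2p_x}|dx|^2+O(r^{-1/10}).
\]
The exponents depend on $N$, and
\[
\lim_{N\to\infty}(p_\tau,p_y,p_x)=\frac{(2m+8,\ m,\ -4)}{3m+8}.
\]
\end{theorem}
\begin{proof}
By Lemma \ref{lem:balance}, Proposition \ref{prop:obstruction} and the invariance of the Brouwer
degree, $\mathcal B_N$ has a zero $\pa_N$ for large $N$, and $\pa_N\to\pa_*$. For this parameter
$\Phi(h)=0$. The metric $g_N=\bar g+h$ is uniformly equivalent to $\bar g$, so it is complete. It
satisfies $E(g_N,W)=0$ for a vector field with $|W|\leq C/s$. Lemma \ref{lem:soliton} shows that
it is Ricci-flat. For $t\geq1$ we have $\bar g=g_+$. In terms of arclength this metric has the
stated form, with exponents $\lambda/|\lambda|$.
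\end{proof}

\section{The limit space}\label{sec:limit}

For $\alpha>0$ let $Y_\alpha=[0,\infty)\times\R^m$ be the metric completion of
$dr^2+r^{-2\alpha}|dx|^2$. We recall its geometry, following \cite{PW,DHPW}.

The map $(r,x)\mapsto(Rr,R^{1+\alpha}x)$ multiplies distances by $R$, and Euclidean motions in $x$
are isometries. So the distance on $\{r=0\}$ is a constant multiple of $|x-x'|^{1/(1+\alpha)}$,
and this set has Hausdorff dimension $m(1+\alpha)$. At each of its points the tangent cone is
$Y_\alpha$ itself, which is a topological half-space. Hence $\mathcal S=\{r=0\}$ and
$\mathcal R=\{r>0\}$.

\begin{lemma}\label{lem:cone}
For large $N$, the blow-downs of the universal cover $X$ of $(M_N,g_N)$ converge to
$(Y_\alpha,0)$, where $\alpha=-p_x$.
\end{lemma}
\begin{proof}
For large $N$ we have $\alpha>0$ and $p_\tau,p_y<1$. The coordinate $x$ extends smoothly over the
Schwarzschild regions and lifts to a $\Z^m$--equivariant map $X\to\R^m$.

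Given $\eta>0$, take $r_0$ large and let $F=(\max(r,r_0),x)\colon X\to Y_\alpha$, where the first
component is $r_0$ off the end. On the end $|dx|$ grows like $r^\alpha$, and elsewhere it is
bounded. So $F$ is $(1+\eta)$--Lipschitz if $r_0$ is large enough.

Conversely, the retraction of $Y_\alpha$ onto $\{r\geq r_0\}$ does not increase length. Paths in
this set lift to $X$ with $\tau$ and $y$ constant, and with length multiplied by at most $1+\eta$.
The fibre of $F$ over $(r,x)$ has diameter at most $C(r_0)+Cr^{\max(p_\tau,p_y)}$.

Thus on balls of radius $R$ about a base point, $F$ distorts distances by at most $C\eta R+o(R)$.
Its image is $r_0$--dense. Rescale using the dilations of $Y_\alpha$, let $R\to\infty$, and then
let $\eta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $m=n-7\geq9$. By Theorem \ref{thm:precise}, $m\alpha\to4m/(3m+8)$ as $N\to\infty$, and this
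limit lies strictly between $1$ and $\frac43$. Fix $N$ so large that $1<m\alpha<2$. By Lemma
\ref{lem:cone}, the asymptotic cone of $X$ is $Y_\alpha$. Its regular set has dimension
$m+1=n-6$. Its singular set has dimension $m+m\alpha\in(n-6,n-5)$.
\end{proof}

\begin{remark*}
A diagonal sequence shows that $Y_\alpha$ with $\alpha=4/(3m+8)$ exactly is a limit of complete
Ricci-flat $(m+7)$--manifolds. For $n=16$ its dimension is $351/35$. Products of copies of $X$
show that, among Ricci-flat limits of unrestricted dimension, the difference
$\dim_{\mathcal H}\mathcal S-\dim_{\mathcal H}\mathcal R$ can be arbitrarily large.
\end{remark*}

\begin{thebibliography}{KRWY}

\bibitem[AM]{AM} V. Agostiniani and L. Mazzieri, \emph{On the geometry of the level sets of
bounded static potentials}, Comm. Math. Phys. 355 (2017).

\bibitem[BD]{BD} E. Bru\`e and Q. Deng, \emph{Topology of two-dimensional collapsed spaces with
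lower Ricci bounds}, arXiv:2606.19189.

\bibitem[CC1]{CC1} J. Cheeger and T. Colding, \emph{On the structure of spaces with Ricci
curvature bounded below I}, J. Differential Geom. 46 (1997).

\bibitem[CC2]{CC2} J. Cheeger and T. Colding, \emph{On the structure of spaces with Ricci
curvature bounded below II}, J. Differential Geom. 54 (2000).

\bibitem[ChN]{ChN} J. Cheeger and A. Naber, \emph{Regularity of Einstein manifolds and the
codimension 4 conjecture}, Ann. of Math. 182 (2015).

\bibitem[CoN]{CoN} T. Colding and A. Naber, \emph{Sharp H\"older continuity of tangent cones for
spaces with a lower Ricci curvature bound and applications}, Ann. of Math. 176 (2012).

\bibitem[DHPW]{DHPW} X. Dai, S. Honda, J. Pan and G. Wei, \emph{Singular Weyl's law with Ricci
curvature bounded below}, Trans. Amer. Math. Soc. Ser. B 10 (2023).

\bibitem[DHN]{DHN} T. Damour, M. Henneaux and H. Nicolai, \emph{Cosmological billiards},
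Class. Quantum Grav. 20 (2003).

\bibitem[ER]{ER} R. Emparan and H. Reall, \emph{Generalized Weyl solutions}, Phys. Rev. D 65
(2002).

\bibitem[FLW]{FLW} P. Figueras, J. Lucietti and T. Wiseman, \emph{Ricci solitons, Ricci flow, and
strongly coupled CFT in the Schwarzschild Unruh or Boulware vacua}, Class. Quantum Grav. 28
(2011).

\bibitem[F]{F} L. Foscolo, \emph{ALF gravitational instantons and collapsing Ricci-flat metrics on
the K3 surface}, J. Differential Geom. 112 (2019).

\bibitem[Ha]{Ha} K. Hattori, \emph{The nonuniqueness of the tangent cones at infinity of
Ricci-flat manifolds}, Geom. Topol. 21 (2017).

\bibitem[HSVZ]{HSVZ} H.-J. Hein, S. Sun, J. Viaclovsky and R. Zhang, \emph{Nilpotent structures
and collapsing Ricci-flat metrics on the K3 surface}, J. Amer. Math. Soc. 35 (2022).

\bibitem[HNW]{HNW} E. Hupp, A. Naber and K.-H. Wang, \emph{Lower Ricci curvature and nonexistence
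of manifold structure}, Geom. Topol. 29 (2025).

\bibitem[KY]{KY} N. Kapouleas and S.-D. Yang, \emph{Minimal surfaces in the three-sphere by
doubling the Clifford torus}, Amer. J. Math. 132 (2010).

\bibitem[KRWY]{KRWY} M. Khuri, M. Reiris, G. Weinstein and S. Yamada, \emph{Gravitational solitons
and complete Ricci flat Riemannian manifolds of infinite topological type}, Pure Appl. Math. Q. 20
(2024).

\bibitem[Ko]{Ko} H. Kodama, \emph{Perturbative uniqueness of black holes near the static limit in
all dimensions}, Prog. Theor. Phys. 112 (2004).

\bibitem[KN]{KN} D. Korotkin and H. Nicolai, \emph{A periodic analog of the Schwarzschild
solution}, arXiv:gr-qc/9403029.

\bibitem[LR]{LR} P. LeFloch and L. Rozoy, \emph{Existence of static axisymmetric solutions to the
Einstein equations}, arXiv:2610.34555.

\bibitem[LM]{LM} R. Lockhart and R. McOwen, \emph{Elliptic differential operators on noncompact
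manifolds}, Ann. Scuola Norm. Sup. Pisa 12 (1985).

\bibitem[Mc]{Mc} S. McCormick, \emph{Static systems with many black holes and positive
cosmological constant}, arXiv:2612.13691.

\bibitem[My]{My} R. C. Myers, \emph{Higher-dimensional black holes in compactified space-times},
Phys. Rev. D 35 (1987).

\bibitem[PW]{PW} J. Pan and G. Wei, \emph{Examples of Ricci limit spaces with non-integer
Hausdorff dimension}, Geom. Funct. Anal. 32 (2022).

\bibitem[SZ]{SZ} S. Sun and R. Zhang, \emph{Collapsing geometry of hyperk\"ahler 4-manifolds and
applications}, Acta Math. 233 (2024).

\bibitem[Zh]{Zh} S. Zhou, \emph{Examples of Ricci limit spaces with infinite bubbles},
arXiv:2611.33884.

\end{thebibliography}
\end{document}
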